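\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\I}{\mathbf{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ST}{\mathbb{S}_T}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tp}{\tilde{\psi}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Puiseux normal form near degenerate orbits]{Puiseux Normal Form for $J$--holomorphic Curves near Degenerate Orbits of a Contact Three--Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $M$ be a contact three--manifold. We show that any finite collection of finite--energy pseudoholomorphic ends in $M\times\R$ becomes, after a smooth change of coordinates near infinity, a collection of plane algebraic branches $(z^n,F(z))$. No condition is placed on the contact form or on the compatible almost complex structure, and the ends need not have unique asymptotic orbits. In particular a finite--energy curve has only finitely many singular points, and its link at infinity is algebraic. An example shows that the result fails in every higher dimension.

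\vspace{.2in}

{\bf Mathematics subject classification:} 32Q65, 53D10

\section{Introduction}

Near a singular point, a pseudoholomorphic curve in an almost complex four--manifold has the topology of a complex algebraic curve. By work of McDuff [12], Micallef and White [13] and Sikorav [17], there are local coordinates in which each branch has the Puiseux form $z\mapsto(z^n,F(z))$. Singular points are therefore isolated, and their links are the iterated torus links of the classical theory [2]. This article concerns the corresponding statement at a puncture of a curve in a symplectisation.

Let $\lambda$ be a contact form on $M$, with Reeb field $X$ and contact structure $\xi$. Let $J$ be a complex structure on $\xi$ compatible with $d\lambda$, extended to $M\times\R$ by $J\partial_a=X$. The energy of a $J$--holomorphic map $\tp=(\psi,a)$ is the supremum of $\int\tp^*d(h(a)\lambda)$ over all nondecreasing smooth $h:\R\to[0,1]$.

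\begin{definition}
An ``end'' is a finite--energy $J$--holomorphic map $\tp:D\setminus\{0\}\to M\times\R$ of the punctured disc such that $a\to+\infty$ at the puncture and $\psi$ has relatively compact image.
\end{definition}

If $M$ is closed, every non--removable puncture of a finite--energy curve is of this kind, up to the sign of $a$. The ``charge'' $T>0$ of an end is the limit of the integrals of $\psi^*\lambda$ over small circles. Write $z=e^{-2\pi(s+\I t)/T}$ with $t\in\ST=\R/T\Z$. Hofer's theorem ([7], [8]; cf.\ [18], Lecture 9) is the following.

\vspace{.1in}

(H) {\em Every sequence $s_\nu\to\infty$ has a subsequence along which
\[\big(\psi(s_\nu+s,t),\ a(s_\nu+s,t)-a(s_\nu,0)\big)\longrightarrow(x(t),s)\quad\text{in }C^\infty_{\rm loc}(\R\times\ST),\]
where $x$ is a $T$--periodic solution of $\dot x=X(x)$.}

\vspace{.1in}

\noindent The image of such an $x$ will be called a ``limit orbit'' of the end.

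Finer descriptions have required further hypotheses. If a limit orbit is nondegenerate or of Morse--Bott type, then it is unique and the convergence is exponential [8], [10], [1]. Harris and Wysocki [6] obtained a holomorphic representation of an end when $\lambda$ is Morse--Bott, the orbit is locally recurrent, and $\mathcal L_XJ=0$; Harris and Paternain [5] studied the converse. The strongest general result is due to Siefring [14], who extended work of Kriener. For nondegenerate and Morse--Bott orbits he found an asymptotic formula for the difference of two ends, and a normal form by finite sums of eigenfunctions in the manner of Micallef and White. The finiteness of intersections in [15] rests on this formula, and the braids of the ends are basic to embedded contact homology (cf.\ [11]).

These arguments start from exponential convergence. At degenerate orbits it can be proved for particular curves, as in [3], but it is false in general. Indeed Siefring [16] constructed ends whose limit orbits fill a torus. For a general contact form it appears not to have been known whether an end can have infinitely many double points. We shall remove all of these hypotheses.

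Let $\cP$ be a closed orbit, parametrized by $\gamma$ with minimal period $\tau$. Choose a unitary frame $e$ of $\xi$ along $\cP$, and let $\theta$ be the rotation number of the linearized flow in this frame, in turns per period. Twisting the frame changes $\theta$ by an arbitrary integer, and we always arrange that $\theta<0$. On a tube around $\cP$ we use the coordinates $(\vartheta,w)\mapsto\exp_{\gamma(\vartheta)}(w\,e(\vartheta))$, where $w$ ranges over a disc $\Delta\subset\C$. Given $r_0$, put
\[\zeta=e^{-2\pi(a-r_0+\I\vartheta)/\tau}.\]
Then $(\zeta,w)$ identifies the product of the tube and $[r_0,\infty)$ with $\{0<|\zeta|\le1\}\times\Delta\subset\C^2$.

\vspace{.1in}

{\bf Theorem 1} (cf.\ section 4) {\em Let $\dim M=3$, let $\lambda$ and $J$ be arbitrary, and let $\tp_1,\dots,\tp_m$ be ends. There are a level $r_0$ and limit orbits $\cP_i$ of $\tp_i$ with the following properties. Here $\tau_i$ and $\theta_i$ are the period and rotation number of $\cP_i$, and $n_i\tau_i$ is the charge of $\tp_i$.

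(i) In $M\times[r_0,\infty)$ the union of the images is a disjoint union of properly embedded half--cylinders, transverse to the levels of $a$. Each $\tp_i$ is an unbranched covering of one of them.

(ii) There is a diffeomorphism $\Phi$ of $M\times[r_0,\infty)$, preserving $a$ and each $\cP_i\times[r_0,\infty)$, which for every $i$ carries the image of $\tp_i$ to a curve
\[\zeta=z^{n_i},\qquad w=F_i(z),\qquad0<|z|\le1,\]
in the tube around $\cP_i$. Each $F_i$ is a polynomial with $\ord_0F_i\ge-n_i\theta_i$.

(iii) If each end has only one limit orbit, then $\Phi$ can be chosen to tend uniformly to the identity as $a\to\infty$.

(iv) If $\Phi$ is not required to preserve $a$, one can arrange that $\Phi\circ\tp_i(z)=(z^{n_i},F_i(z))$ near $z=0$ for every $i$, in suitable holomorphic coordinates on the domains.}

\vspace{.1in}

Thus the link cut out by a high level is independent of the level up to isotopy, and is a union of algebraic links around closed orbits. The same holds for ends with $a\to-\infty$. It follows that, for closed $M$, the image of a finite--energy curve has only finitely many singular points (Corollary 1).

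In the Morse--Bott case the coordinates of [14] are more closely controlled at infinity than ours. Some loss is unavoidable: in general $\Phi$ can be neither translation--invariant nor bi--Lipschitz (section 6), and the hypothesis of (iii) is plainly necessary. Invariant coordinates, as in [6], do exist under the symmetry condition alone.

\vspace{.1in}

{\bf Theorem 2} (cf.\ section 5) {\em Suppose that $\dim M=3$ and $\mathcal L_XJ=0$ near a closed orbit $\cP$. Then $\cP$ has a flow--invariant neighbourhood $U$ with a biholomorphism
\[(Z,W):U\times\R\longrightarrow\{Z\ne0,\ |W||Z|^\theta<1\}\subset\C^2\]
under which translations act linearly. Near the puncture and up to holomorphic reparametrization, the ends converging to $\cP$ are exactly the maps $(z^n,F(z))$ with $F$ holomorphic and $\ord_0F>-n\theta$.}

\vspace{.1in}

In particular every polynomial whose order exceeds the bound of Theorem 1 occurs in this case. The one remaining assumption of Theorem 1, on the dimension, cannot be dropped.

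\vspace{.1in}

{\bf Theorem 3} (cf.\ section 6) {\em In every odd dimension $\ge5$ there are a contact manifold, a compatible $J$, and two ends whose images meet at arbitrarily high levels but do not coincide above any level.}

\vspace{.1in}

To prove Theorem 1 we write one end as a graph over another, wherever the two are close. If they stay close, the similarity principle (cf.\ [4]), applied on the whole half--cylinder, replaces exponential decay. If they approach and then separate, we show that the graph has the same winding number at the beginning and at the end of the encounter, and hence no zeros in between. The spectral theory of Hofer, Wysocki and Zehnder [9] then orders the distances between the strands by their winding numbers. The idea of sorting strands by their orders of contact is taken from [13] and [14].

\section{Local model of a pair of ends}

Until section 6 we assume $\dim M=3$. Give $M$ the metric $\lambda\otimes\lambda+d\lambda(\cdot,J\cdot)$. Give $\xi$ the Hermitian connection $\nabla$ obtained by projecting the Levi--Civita connection and taking its complex--linear part. The flow preserves $\xi$ and $d\lambda$, so on sections of $\xi$ we have $-J\mathcal L_X=-J\nabla_X-S$ for a symmetric endomorphism $S$. For any loop $c:\ST\to M$ define a self--adjoint operator on $c^*\xi$ by
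\[A_c=-J\nabla_t-S(c(t)).\]
If $c$ is a Reeb orbit, this is the usual asymptotic operator.

In a unitary frame $A_c=-\I\partial_t-V(t)$, where $V$ is a real symmetric matrix. We use the following facts from [9], section 3. Eigenfunctions have no zeros. Their winding number depends only on the eigenvalue, and is a nondecreasing function of it. For each $k\in\Z$ there are exactly two eigenvalues $\mu_k^-\le\mu_k^+$ of winding number $k$, counted with multiplicity. Thus $\mu_k^+<\mu_{k+1}^-$. We call the real plane $E_k$ spanned by the corresponding eigenfunctions the $k$--th ``band''. By perturbation theory $\mu_k^\pm$ and $E_k$ depend continuously on $V$, and $|\mu_k^\pm-2\pi k/T|\le\sup|V|$.

The argument $\varphi$ of a solution of $A_c\eta=\mu\eta$ satisfies $\dot\varphi=\mu+\langle Ve^{\I\varphi},e^{\I\varphi}\rangle$. If $\mu_k^-<\mu_k^+$, the difference of the arguments of the two eigenfunctions is periodic and can cross $\pi\Z$ in only one direction, so it avoids $\pi\Z$. If $\mu_k^-=\mu_k^+$, every nonzero element of $E_k$ is an eigenfunction. In either case,
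\begin{equation}\label{band}
\text{every nonzero element of $E_k$ is nowhere zero, with winding number $k$.}
\end{equation}
Suppose $c$ is the $N$--fold cover of an orbit, with the frame pulled back from that orbit. Comparison with the equation for $\mu=0$, which is the linearized flow, gives
\begin{equation}\label{rot}
\mu_k^-\le0\ \Longrightarrow\ k\le N\theta.
\end{equation}

Now let $\tp$ be an end of charge $T$, and put $A(s)=A_{\psi(s,\cdot)}$. By (H), all derivatives of $\tp$ are bounded, and
\begin{equation}\label{slow}
\tp_s-\partial_a\to0,\qquad\tp_t-X\to0\qquad(s\to\infty).
\end{equation}

\begin{lemma}\label{frame}
There is a unitary frame of $\psi^*\xi$ in which $\nabla_s=\partial_s+\I\beta_0(s,t)$ and $\nabla_t=\partial_t+\I\beta(s)$, where $\beta_0\to0$, $\beta'\to0$ and $\beta$ is bounded. Moreover there is $c>0$ such that one of the following holds.

{\rm(N)} For large $s$, $A(s)$ has no eigenvalue in $[-c,c]$.

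{\rm(D)} The distance from $0$ to the spectrum of $A(s)$ tends to zero. There is an integer $k_0$ such that, for large $s$, all eigenvalues in $[-c,c]$ have winding number $k_0$.
\end{lemma}

\begin{proof}
Multiplying any unitary frame by a suitable $e^{\I\chi}$, we make $\beta$ independent of $t$ and give $\beta_0$ mean zero on each circle. The curvature $\beta'-\partial_t\beta_0$ tends to zero because $\psi_s\to0$. Averaging in $t$ gives $\beta'\to0$, and then $\beta_0\to0$. In this frame $A(s)=-\I\partial_t+\beta(s)-S$, so
\begin{equation}\label{beta}
|\mu_k^\pm(s)-2\pi k/T-\beta(s)|\le C.
\end{equation}

The loops $x$ occurring in (H) form a compact connected set $\Omega$, since they are the limit points of a relatively compact path. Suppose $\ker A_x=0$ for some $x\in\Omega$. The time shifts of $x$ then form an isolated circle among the $T$--periodic solutions, so this circle contains $\Omega$, and (N) holds. By continuity, two eigenvalues with fixed labels lie on opposite sides of zero for all large $s$. Hence $\beta$ is bounded by \eqref{beta}.

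Otherwise $\ker A_x\ne0$ for all $x\in\Omega$, and the distance from $0$ to the spectrum of $A(s)$ tends to zero. For some $c>0$ and all large $s$, the eigenvalues in $[-c,c]$ share one winding number. If not, some $A_x$ would have kernel elements of different winding numbers. This common number is locally constant in $s$, hence constant. Again \eqref{beta} bounds $\beta$.
\end{proof}

Winding numbers over $\tp$ will refer to this frame. By the Arzel\`a--Ascoli theorem, any sequence $s_\nu\to\infty$ has a subsequence along which the coefficients of $A(s_\nu+s)$ converge locally uniformly to those of some $A_x$, written in a unitary frame along $x$. In particular, for each $k$,
\begin{equation}\label{gap}
\liminf_{s\to\infty}\big(\mu_{k+1}^-(s)-\mu_k^+(s)\big)>0.
\end{equation}

Let $\tp'$ be a second end of the same charge; we allow $\tp'=\tp$. From now on $z=(s,t)$ and $z'$ also denote points of the half--cylinders. For $v\in\xi_{\psi(z)}$ put
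\[\cE(z,v)=(\exp_{\psi(z)}v,\ a(z)).\]
By \eqref{slow} there is $\delta_0>0$ such that, for large $s$ and $|v|<\delta_0$, the map $\cE$ is a local diffeomorphism and the discs $\cE(z,\cdot)$ are uniformly transverse to $\tp'$. In this range we consider the equation
\begin{equation}\label{match}
\tp'(z')=\cE(z,v).
\end{equation}

\begin{definition}
A ``sheet'' of $\tp'$ over $\tp$ is a smooth solution $z\mapsto(v(z),z'(z))$ of \eqref{match}, defined on $I\times\ST$ for an interval $I$. We denote it simply by $v$.
\end{definition}

\begin{lemma}\label{sheets}
(a) The number of solutions of \eqref{match} over a point $z$ is uniformly bounded. Each extends uniquely to a local solution. For these $\nabla v$ is uniformly bounded, and $\nabla_sv\to0$ uniformly as $s\to\infty$.

(b) Let $R,\varepsilon>0$. Every solution with $s$ sufficiently large and $|v|$ sufficiently small lies on a sheet over $[s-R,s+R]$ whose $C^1$ norm is less than $\varepsilon$.

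(c) There is a function $\varepsilon(s)\to0$ such that every sheet satisfies
\[|\nabla_sv-A(s)v|\le\big(C|v|+C|\nabla v|+\varepsilon(s)\big)\,|v|.\]
\end{lemma}

\begin{proof}
(a) The implicit function theorem applies with uniform constants. This gives the local solutions and the bound on $\nabla v$. It also shows that the points $z'$ occurring over a given $z$ are uniformly separated. They lie on one level circle of $\tp'$, whose length is bounded, so their number is bounded. Both $\tp'_s$ and the image under $\cE$ of the horizontal lift of $\partial_s$ equal $\partial_a+o(1)$. That lift is therefore within $o(1)$ of the tangent plane to the graph of $v$, and $\nabla_sv\to0$.

(b) Take solutions $(z_\nu,v_\nu,z'_\nu)$ with $s_\nu\to\infty$ and $v_\nu\to0$. Move $z_\nu$ and $z'_\nu$ to the origin, and subtract their common value of $a$. By (H), along a subsequence the two ends converge to cylinders over $T$--periodic solutions with the same initial point. These cylinders coincide, so the limiting equation has the solution $v=0$, $z'=z$. The implicit function theorem gives sheets over $[-R,R]$ which converge to it in $C^1$. By local uniqueness they contain the given solutions.

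(c) Use $\nabla$ to split the tangent bundle of $\psi^*\xi$ into horizontal and vertical parts, and let $j_{11},j_{12},j_{21},j_{22}$ be the blocks of $\cE^*J$. They are smooth functions of $v$ and of the $1$--jet of $\tp$. At $v=0$ the off--diagonal blocks vanish, $j_{11}\partial_s=\partial_t$ and $j_{22}=J$. The graph of $v$ is $J$--holomorphic exactly when
\[j_{21}\partial_s+j_{22}\nabla_sv=\nabla v\,(j_{11}\partial_s+j_{12}\nabla_sv).\]
After multiplication by $-J$ this becomes
\begin{equation}\label{graph}
Lv:=\nabla_sv+J\nabla_tv+S_1v=Q(v),\qquad|Q(v)|\le C|v|(|v|+|\nabla v|).
\end{equation}
Here $S_1v$ is the linear part of $-Jj_{21}\partial_s$, and $Q$ is a smooth function of $v$, $\nabla v$ and the $1$--jet of $\tp$. Over an orbit cylinder, $j_{21}\partial_s$ is the vertical part of $\cE^*X$. Its linear part defines the linearized flow, so $S_1=S$ there. By \eqref{slow}, $S_1-S\to0$ along $\tp$.
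\end{proof}

\section{Asymptotic comparison of sheets}

We fix a finite family of ends of charge $T$. All constants are chosen simultaneously for all ordered pairs in the family. We write $\|v(s)\|$ for the $L^2$ norm on the circle $\{s\}\times\ST$, and $m(s)=\max_t|v(s,t)|$.

\begin{lemma}\label{kernel}
There are $\varepsilon_0,K>0$ with the following property for all large $s$. If $\eta\ne0$ and $\|A(s)\eta\|\le\varepsilon_0\|\eta\|$, then {\rm(D)} holds and $\eta=\exp(2\pi\I k_0t/T+q(t))$, where $q$ is periodic with oscillation at most $K$.
\end{lemma}

\begin{proof}
Suppose $s_\nu\to\infty$, $\|\eta_\nu\|=1$ and $\|A(s_\nu)\eta_\nu\|\to0$. Then (N) fails, and $\eta_\nu$ is bounded in $H^1$. A subsequence converges uniformly to a nonzero element of some $\ker A_x$. This element is nowhere zero and has winding number $k_0$. The lemma follows by contradiction.
\end{proof}

By Lemma \ref{sheets} we may choose $\delta>0$ and $s_*$ such that every solution of \eqref{match} with $s\ge s_*$ and $|v|\le\delta$ lies on a sheet over $[s-1,s+1]$ and satisfies
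\begin{equation}\label{ineq}
|\nabla_sv-A(s)v|\le\tfrac12\varepsilon_0|v|.
\end{equation}
Fix $\delta'\in(0,\delta]$. Since $\nabla v$ is bounded, the condition $m(s)\ge\delta'$ gives a positive lower bound for $\|v(s)\|$. Since $\nabla_sv\to0$, we conclude from \eqref{ineq} that
\begin{equation}\label{neutral}
\text{Lemma \ref{kernel} applies to $v(s,\cdot)$ whenever $\delta'\le m(s)\le\delta$ and $s\ge s(\delta')$.}
\end{equation}
Increase $s_*$ so that $s_*\ge s(\delta)$.

From now on we consider only sheets which are maximal subject to $I\subset[s_*,\infty)$ and $m\le\delta$. Every solution of \eqref{match} with $s$ large and $|v|$ small lies on one. The interval $I$ is closed, and $m=\delta$ at every endpoint other than $s_*$. Call a sheet a ``tail'' if $I$ is unbounded, and an ``excursion'' if $I$ is bounded and does not contain $s_*$. By Lemma \ref{sheets}(a), the number of sheets over any one circle is bounded. Hence all but finitely many sheets are excursions.

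\begin{proposition}\label{nozero}
There are $s^*$ and $C$ such that every sheet $v\not\equiv0$ has no zeros in $s\ge s^*$, and satisfies there
\begin{equation}\label{harnack}
|v(s,t)|\le Ce^{C|s-s'|}\,|v(s',t')|.
\end{equation}
Excursions occur only in case {\rm(D)}, and have winding number $k_0$.
\end{proposition}

\begin{proof}
Any bounded measurable function $p$ on $I\times\ST$ can be written as $(\partial_s+\I\partial_t)f$, where $f\in W^{1,4}_{\rm loc}$ and
\[f=f_0(s)+f_1(s,t),\qquad|f_0'|\le\sup|p|,\qquad|f_1|\le C\sup|p|,\]
with $C$ independent of $I$. To see this, extend $p$ by zero and let $f_0$ be a primitive of its mean over $t$. Let $f_1$ be its convolution with the integrable kernel
\[\frac1{2T}\Big(\coth\frac{\pi(s+\I t)}T-\operatorname{sgn}s\Big).\]
By \eqref{ineq} and Lemma \ref{frame}, $|(\partial_s+\I\partial_t)v|\le C|v|$. Take $p=v^{-1}(\partial_s+\I\partial_t)v$, with $p=0$ where $v=0$. Then $h=e^{-f}v$ is a holomorphic function of $s+\I t$.

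Suppose $v$ is a tail. Then $|h|\le Ce^{Cs}$, so $h$ is meromorphic at the puncture. Thus $h=e^{2\pi k(s+\I t)/T}(b+o(1))$ for some $k\in\Z$ and $b\ne0$. For large $s$ the sheet has no zeros, and $\log|v|=\operatorname{Re}f_0(s)+2\pi ks/T+O(1)$. This gives \eqref{harnack}. There are finitely many tails, so one choice of $s^*$ and $C$ serves for all of them. We also take $s^*$ beyond the finitely many bounded intervals $I$ which contain $s_*$.

Suppose $v$ is an excursion. By \eqref{neutral}, case (D) holds, and on both boundary circles $v$ has no zeros and winding number $k_0$. The same is true of $h$, so $h$ has no zeros by the argument principle. Write
\[h=\exp\big(2\pi k_0(s+\I t)/T+H\big),\]
with $H$ holomorphic and single--valued. By Lemma \ref{kernel} and the bound on $f_1$, the oscillation of $H$ on each boundary circle is bounded by a constant independent of the excursion. The mean $H_0$ of $H$ over a circle does not depend on the circle. The maximum principle therefore bounds $H-H_0$ everywhere. Hence
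\[\log|v|=\operatorname{Re}(f_0(s)+H_0)+2\pi k_0s/T+O(1)\]
uniformly, and \eqref{harnack} follows.
\end{proof}

Each nonzero sheet thus has a well--defined winding number in $s\ge s^*$, and only finitely many values occur. The next lemma takes the place of an asymptotic formula.

\begin{lemma}\label{blowup}
Let $v_\nu$ be nonzero sheets over $\tp$ with winding number $k$. Suppose $s_\nu\to\infty$ and $\|v_\nu(s_\nu)\|\to0$. Then along a subsequence $A(s_\nu)\to A_x$ and
\[\frac{v_\nu(s_\nu+s,t)}{\|v_\nu(s_\nu)\|}\longrightarrow(e^{sA_x}\eta)(t)\]
locally uniformly on $\R\times\ST$, where $\eta$ is a unit vector in the band $E_k$ of $A_x$.
\end{lemma}

\begin{proof}
By Lemma \ref{sheets}(b) the translated sheets are defined on arbitrarily long cylinders and tend to zero in $C^1_{\rm loc}$. By \eqref{harnack} the normalized sheets are locally bounded above and away from zero. Lemma \ref{sheets}(c) and elliptic estimates bound them in $W^{1,4}_{\rm loc}$. A subsequence therefore converges locally uniformly to a solution $v_\infty$ of $\partial_sv_\infty=A_xv_\infty$. This solution is nowhere zero, has winding number $k$, and is $O(e^{C|s|})$.

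The growth bound leaves only finitely many terms in the eigenfunction expansion $v_\infty=\sum e^{\mu s}\eta_\mu$. The term with the largest $\mu$ dominates as $s\to+\infty$, and the term with the smallest $\mu$ dominates as $s\to-\infty$. Both therefore have winding number $k$. By monotonicity of winding numbers, so do all the terms.
\end{proof}

It follows that, as $s\to\infty$ and $\|v(s)\|\to0$, uniformly over sheets of winding number $k$,
\begin{equation}\label{rate}
\mu_k^-(s)-o(1)\le\log\frac{\|v(s)\|}{\|v(s-1)\|}\le\mu_k^+(s)+o(1).
\end{equation}
Call a sheet ``neutral'' if (D) holds and its winding number is $k_0$.

\begin{lemma}\label{sign}
Let $v$ be a nonzero sheet which reaches $s^*$ and has winding number $k$. If $v$ is not neutral, then it is a tail and tends to zero, and in case {\rm(D)} we have $k<k_0$. In all cases $\limsup\mu_k^-(s)\le0$.
\end{lemma}

\begin{proof}
For neutral sheets the last assertion is contained in (D). Any other sheet is a tail by Proposition \ref{nozero}, and tends to zero by \eqref{neutral}. Lemma \ref{frame} gives $|\mu_k^-(s)|>c$ for large $s$, so the sign of $\mu_k^-(s)$ is eventually constant. It cannot be positive, by \eqref{rate}. Hence $\mu_k^-(s)<-c$, which in case (D) forces $k<k_0$.
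\end{proof}

\begin{proposition}\label{order}
Let $v_\nu$ and $v'_\nu$ be nonzero sheets over the same end, with winding numbers $k<k'$. Suppose $s_\nu\to\infty$ and both $\|v_\nu(s_\nu)\|$ and $\|v'_\nu(s_\nu)\|$ tend to zero. Then
\[\|v_\nu(s_\nu)\|/\|v'_\nu(s_\nu)\|\to0.\]
\end{proposition}

\begin{proof}
By Lemma \ref{sign}, $v_\nu$ is not neutral, since otherwise $k'>k_0$. We may therefore assume that it is one fixed tail $v$, tending to zero. Put $R_\nu(s)=\|v(s)\|/\|v'_\nu(s)\|$. By \eqref{gap}, \eqref{rate} and Lemma \ref{sheets}(b), there are $g,\delta'>0$ and a large $s'$ with the following property. If $s\ge s'$ and $\|v'_\nu(s)\|\le\delta'$, then $v'_\nu$ is defined at $s-1$ and
\[R_\nu(s)\le e^{-g}R_\nu(s-1).\]
Descend from $s_\nu$ in unit steps, and stop at the first level $s_\nu-j_\nu$ at which one of these two conditions fails. Lemma \ref{sheets}(b) gives $j_\nu\to\infty$.

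The numbers $R_\nu(s_\nu-j_\nu)$ are bounded. This is clear if $\|v'_\nu(s_\nu-j_\nu)\|>\delta'$. Otherwise $s_\nu-j_\nu\in[s'-1,s')$, and $v'_\nu$ is one of the finitely many nonzero sheets defined at $s'$. These have no zeros over $[s'-1,s']$. Hence $R_\nu(s_\nu)\le Ce^{-gj_\nu}\to0$.
\end{proof}

\section{Holomorphic parametrization of the ends}

We now take the ends of Theorem 1. Choose levels $r_\nu\to\infty$. By (H) we may assume that, near the level $r_\nu$, each $\tp_i$ converges to the cylinder over a limit orbit $\cP_i$. Adjoin the half--cylinders over these orbits to the family.

An end of charge $T$ may be regarded as $dT$--periodic in $t$ without changing its image. We may therefore assume that commensurable charges are equal. Ends with incommensurable charges have no common limit orbit, and so are disjoint at high levels. Section 3 applies to each class of equal charge.

By \eqref{slow}, at high levels each end is a proper immersion transverse to the levels. An intersection of two ends, or of an end with itself, is a solution of \eqref{match} with $v=0$. At high levels it lies on a sheet which vanishes identically, by Proposition \ref{nozero}. All the local pieces through such a point therefore coincide. So the union $\Gamma$ of the images is a properly embedded surface at high levels, on which $a$ is a proper submersion. Its components are half--cylinders, and each end is a finite covering of one of them. This proves (i). The slices $\Gamma_r=\Gamma\cap\{a=r\}$ form a smooth family of links in $M$.

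\vspace{.1in}

Fix one of the orbits $\cP=\cP_i$. The ends assigned to it have a common charge $T=N\tau$. In the tube around $\cP$, the circle of such an end at the level $r_\nu$ is the graph of a $C^1$--small function $\ST\to\C$. This function is determined up to the shift $\vartheta\mapsto\vartheta+\tau$. Collect all these functions and their shifts, and discard repetitions. After passing to a subsequence we obtain a finite set $\mathcal B$ of ``strands'' $w_i=w_i^\nu$, with an action of $\Z/N\Z$ whose generator $\sigma$ satisfies
\[w_{\sigma i}(\vartheta)=w_i(\vartheta+\tau).\]
Distinct strands are everywhere distinct, because $\Gamma_{r_\nu}$ is embedded. The orbit itself gives a strand $w_0=0$. Put $d_{ij}=\|w_i-w_j\|$. Let $E_k$ now denote the bands of the $N$--fold cover of $\cP$, in the frame $e$.

\begin{lemma}\label{strands}
After passing to a subsequence, there are integers $\kappa_{ij}=\kappa_{ji}\ge-N\theta$, for $i\ne j$, with the following properties as $\nu\to\infty$.

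(a) $(w_i-w_j)/d_{ij}$ converges uniformly to a unit vector in $E_{-\kappa_{ij}}$.

(b) If $\kappa_{il}>\kappa_{ij}$, then $d_{il}=o(d_{ij})$.

(c) With $\kappa_{ii}=\infty$, we have $\kappa_{jl}\ge\min(\kappa_{ij},\kappa_{il})$.
\end{lemma}

\begin{proof}
Let $z_i(\vartheta)$ be the point in the domain of the relevant end which is mapped to $(\vartheta,w_i(\vartheta),r_\nu)$. By (H), $z_i(\vartheta)-z_i(0)\to(0,\vartheta)$ uniformly. As in Lemma \ref{sheets}(b), the strand $j$ lies on a sheet $v_{ij}$ over the end of the strand $i$, and this sheet tends to zero near the level $r_\nu$.

Read $v_{ij}$ in a unitary frame on the tube which extends $e$. In the coordinates $(\vartheta,w)$, the exponential image of $v$ at $(\vartheta,w_i(\vartheta))$ is $(\vartheta,w_i(\vartheta)+v)+o(|v|)$. Since $w_j$ is $C^1$--small, it follows that
\[w_j(\vartheta)-w_i(\vartheta)=(1+o(1))\,v_{ij}(z_i(\vartheta))\]
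uniformly in $\vartheta$. Along a subsequence, the change from this frame to that of Lemma \ref{frame} converges to a loop of unit complex numbers. For fixed $i$ it shifts all winding numbers by the same integer.

Now (a) follows from Lemma \ref{blowup}, and (b) from Proposition \ref{order}. The bound $\kappa_{ij}\ge-N\theta$ follows from Lemma \ref{sign} and \eqref{rot}. If (c) failed, (b) would give $d_{ij}=o(d_{jl})$ and $d_{il}=o(d_{jl})$, contrary to the triangle inequality.
\end{proof}

We deform the strands to polynomials in two steps. Let $k$ range over the finite values of the $\kappa_{ij}$; these are positive because $\theta<0$. By (c), the relation $\kappa_{il}>k$ is an equivalence relation on $\mathcal B$, and it is invariant under $\sigma$. Let $m_{i,k}$ be the average of the strands in the class of $i$. Let $\pi_k$ be the orthogonal projection onto $E_{-k}$, which commutes with the shift. Define
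\[y_{i,k}=\pi_k(m_{i,k}-m_{0,k}).\]
Then $y_{0,k}=0$ and $y_{\sigma i,k}(\vartheta)=y_{i,k}(\vartheta+\tau)$.

Let $i\ne j$. If $k<\kappa_{ij}$, then $i$ and $j$ belong to the same class. If $k\ge\kappa_{ij}$, then (b) gives $m_{i,k}-m_{j,k}=w_i-w_j+o(d_{ij})$. With (a), and the orthogonality of different bands, we obtain in the uniform norm
\begin{equation}\label{sort}
y_{i,k}-y_{j,k}=\begin{cases}0,&k<\kappa_{ij},\\ w_i-w_j+o(d_{ij}),&k=\kappa_{ij},\\ o(d_{ij}),&k>\kappa_{ij}.\end{cases}
\end{equation}
By (a) and \eqref{band}, $\min|w_i-w_j|$ is at least a fixed multiple of $d_{ij}$. For large $\nu$, the linear homotopy from $w_i$ to $\sum_ky_{i,k}$ therefore keeps the strands disjoint.

For the second step, write the asymptotic operator as $-\I\partial_\vartheta-V$, where $V$ is $\tau$--periodic. Let $E^\rho_{-k}$ be the bands of $-\I\partial_\vartheta-\rho V$, for $0\le\rho\le1$. Their orthogonal projections depend smoothly on $\rho$ and commute with the shift. Parallel transport along this family of planes gives real--linear isomorphisms $I_k^\rho:\C\to E^\rho_{-k}$ such that
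\[(I_k^0c)(\vartheta)=c\,e^{-2\pi\I k\vartheta/T},\qquad(I_k^\rho c)(\vartheta+\tau)=\big(I_k^\rho(e^{-2\pi\I k/N}c)\big)(\vartheta).\]
By \eqref{band} and compactness, $|(I_k^\rho c)(\vartheta)|$ is comparable to $|c|$, uniformly in $\rho$ and $\vartheta$.

Define $c_{i,k}\in\C$ by $y_{i,k}=I_k^1c_{i,k}$. By \eqref{sort}, the difference $c_{i,k}-c_{j,k}$ vanishes for $k<\kappa_{ij}$, is comparable to $d_{ij}$ for $k=\kappa_{ij}$, and is $o(d_{ij})$ for $k>\kappa_{ij}$. For large $\nu$, the strands $\sum_kI_k^\rho c_{i,k}$ are therefore disjoint for every $\rho$. At $\rho=0$ they are the values on $|z|=1$ of the polynomials
\[P_i(z)=\sum_kc_{i,k}z^k,\qquad P_{\sigma i}(z)=P_i(e^{-2\pi\I/N}z).\]
The lowest term of $P_i-P_j$ dominates the others, so $P_i-P_j$ has no zeros in $0<|z|\le1$. Both homotopies commute with the shift, fix $w_0$, and stay arbitrarily close to $\cP$. They thus define an isotopy of closed braids in the tube.

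Do this for each of the orbits, in disjoint tubes. Fix one large $\nu$ and put $r_0=r_\nu$. Let $\Gamma^0$ be the union of the curves $(\zeta,w)=(z^N,P_i(z))$, $0<|z|\le1$. It is an embedded surface transverse to the levels. If the stabilizer of $i$ has order $d$, then $P_i(z)=F(z^d)$ for a polynomial $F$. The corresponding component is parametrized injectively by $(z^{N/d},F(z))$, and $\ord_0F\ge-(N/d)\theta$. Composing with a power of $z$ gives the form stated in (ii) for each original end which covers this component.

We have shown that $\Gamma_{r_0}$ is isotopic to $\Gamma^0_{r_0}$, and both $\Gamma_r$ and $\Gamma_r^0$ are smooth families of links. The isotopy extension theorem gives a smooth family of diffeomorphisms $\Phi_r$ of $M$ with $\Phi_r(\Gamma_r)=\Gamma_r^0$, taking each $\cP_i$ to itself. Then $\Phi(p,r)=(\Phi_r(p),r)$ satisfies (ii).

\vspace{.1in}

Suppose each end has a single limit orbit. If $r_0$ is large, every $\Gamma_r$ is then a closed braid in the tubes, and it converges to the orbits. Choose a smooth positive function $\rho(r)\to0$, smaller than the radii of the tubes, such that $\Gamma_r$ and $\Gamma_r^0$ lie in $|w|<\rho(r)/2$. At $r=r_0$ we require the same of the isotopy above. Divide $w$ by $\rho(r)$, extend the isotopies by diffeomorphisms which preserve $\vartheta$ and are supported in $|w|<1$, and scale back. The resulting $\Phi_r$ moves points by $O(\rho(r))$. This proves (iii).

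For (iv), consider a component of $\Gamma$. It is finitely covered by a punctured disc, so it is conformally a punctured disc $0<|y|\le1$. Each end covering it is given by $y=z^d$ in a suitable holomorphic coordinate. In terms of $y$ and the injective parameter of the corresponding component of $\Gamma^0$, the map $\Phi$ is an orientation--preserving diffeomorphism $g$ of the punctured disc. Alter $g$ in a collar so that it is the identity near $|y|=1$.

Conjugating $g$ by longer and longer translations of the half--cylinder gives a smooth isotopy $g_\rho$, with $g_1=g$ and $g_0={\rm id}$. Take disjoint closed tubular neighbourhoods of the components of $\Gamma^0$, with normal coordinate $q$ in the unit disc. On each of them apply the map
\[(y,q)\mapsto(g^{-1}_{\chi(|q|)}(y),q),\]
where $\chi=1$ near $0$ and $\chi=0$ near $1$. These maps extend by the identity to a diffeomorphism, and its composition with $\Phi$ satisfies (iv). Theorem 1 is proved.

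\vspace{.1in}

By the choice of $r_\nu$, any prescribed limit orbit of $\tp_1$ can serve as $\cP_1$. The proof has used only (H) and the invariance of $\xi$ and its area form under the flow. These properties persist when $(a,X)$ is replaced by $(-a,-X)$. So the theorem holds also for ends with $a\to-\infty$, with these signs reversed.

\begin{corollary}
Let $M$ be a closed three--manifold, with $\lambda$ and $J$ arbitrary. The union of finitely many nonconstant finite--energy curves in $M\times\R$, each defined on a connected closed Riemann surface with finitely many punctures, is an embedded surface away from finitely many points.
\end{corollary}

\begin{proof}
After filling in removable punctures, the curves are proper. By Theorem 1(i) the singular points of the union lie in a compact set. By [13] they are isolated.
\end{proof}

\section{The classical model: $\mathcal L_XJ=0$}

We turn to the setting of [6], without assuming recurrence or the Morse--Bott condition. The solution of a $\bar\partial$--equation on a transverse disc is used here as it is there.

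If $\mathcal L_XJ=0$ near $\cP$, then the Reeb flow $\phi_t$ preserves the metric near $\cP$. Let $\Delta$ be the exponential image of a small round disc in $\xi_{\gamma(0)}$. The isometry $\alpha=\phi_\tau$ maps $\Delta$ to itself, and $\Delta$ sweeps out an invariant tube $U$. Thus local recurrence is automatic.

Projection along $X$ transfers $J$ to a complex structure on $\Delta$, which $\alpha$ preserves. By uniformization there is a holomorphic coordinate $w$ in which $\Delta$ is a round disc and $\alpha(w)=e^{2\pi\I\theta}w$. On the covering $(t,w)\mapsto\phi_t(w)$ of $U$ we have $\lambda=dt+\omega$, where $\omega$ is an $\alpha$--invariant $1$--form on $\Delta$.

After shrinking $\Delta$, solve $\bar\partial g=\I\omega^{0,1}$ with $g$ smooth up to the boundary. Averaging over the closure of the group generated by $\alpha$, we may assume $g\circ\alpha=g$. Rescale $w$ so that $\Delta$ is the unit disc, and put
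\[u=a+\I t+g(w).\]
The forms $dw$ and $du=(da+\I\lambda)+(\partial g-\I\omega^{1,0})$ are of type $(1,0)$. Hence $(u,w)$ identifies $U\times\R$ biholomorphically with the quotient of $\C\times\Delta$ by $(u+\I\tau,w)\sim(u,\alpha(w))$. The functions
\[Z=e^{-2\pi u/\tau},\qquad W=w\,e^{2\pi\theta u/\tau}\]
descend to this quotient and map it bijectively onto $\{Z\ne0,\ |W||Z|^\theta<1\}$. Translation in $a$ multiplies $Z$ and $W$ by positive constants. Note that $|w|=|W||Z|^\theta$.

Along an end converging to $\cP$, the function $Z$ is holomorphic, has no zeros, and tends to zero. So $Z=z^n$ in a suitable holomorphic coordinate. Since $|w|\to0$, the function $W=F(z)$ extends holomorphically, with $\ord_0F>-n\theta$.

Conversely, along any such map $|w|\to0$ and $a\to\infty$. Its derivatives in cylindrical coordinates are bounded, so its energy is finite by Stokes' theorem. This proves Theorem 2. The functions defined on quasi--sectors in [6] correspond to the branches of $w=z^{n\theta}F(z)$.

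\section{Degenerate examples and dimension five}

We recall a construction from [16], sections 3 and 4. Let $f(x,y)$ be a smooth function, put $\lambda_0=e^f(d\vartheta+x\,dy)$ with $\vartheta\in\R/2\pi\Z$, and let $J_0$ be the lift of the standard complex structure of the $(x,y)$--plane. If
\[(x',y')=\nabla f,\qquad\vartheta'=-xy',\qquad a'=e^f,\]
then
\[\tp_0(s,t)=\big(\vartheta(s)+t,\ x(s),\ y(s),\ a(s)\big)\]
is $J_0$--holomorphic. Its energy is finite if $f$ is bounded along the gradient line.

For $f=-(x^2+y^2)^2$ we obtain an end whose distance from its limit orbit is comparable to $a^{-1/2}$. The polynomial models converge exponentially. So the map $\Phi$ of Theorem 1(ii) cannot in general be bi--Lipschitz for the product metric, nor can it commute with translations.

Now take $y\in\R/2\pi\Z$, and call the resulting three--manifold $M_0$. Near $x=0$ let
\[f=e^{1/x}\big(\sin(y+1/x)-\tfrac54\big)\quad(x<0),\qquad f=0\quad(x\ge0).\]
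Siefring shows that there is a gradient line with $x\to0^-$ along which $y+1/x$ is bounded, where $y$ is lifted to $\R$. Thus $\tp_0$ is an end of charge $2\pi$ which spirals towards the torus $x=0$. Since $\log(-f)=1/x+O(1)$ and $f$ increases along the line, we have
\begin{equation}\label{mono}
-y(s)/2\pi=p_0(s)+O(1),\qquad\text{where $p_0=\tfrac1{2\pi}\log(-f)$ decreases to $-\infty$.}
\end{equation}

We add a normal direction which twists over the torus, so that the bound on $\beta$ in Lemma \ref{frame} fails. With $y\in\R$, $|x|<1$ and $w\in\C$ small, put
\[\Theta=dw-\frac{\I y}{2\pi}\,w\,d\vartheta,\qquad\lambda=\lambda_0+\tfrac12\operatorname{Im}(\bar w\,\Theta).\]
The form $\lambda$ is invariant under the map
\[(\vartheta,x,y,w)\mapsto(\vartheta,x,y+2\pi,e^{\I\vartheta}w).\]
It defines a contact form on the quotient $M$, which is an open five--manifold.

Add $|\Theta|^2$ to the metric of $(\lambda_0,J_0)$, and let $J$ be the compatible complex structure obtained from this metric by polar decomposition. Along $w=0$ we have $\xi=\xi_0\oplus\C$ and $J=J_0\oplus\I$, so $\tp_0$ is an end in $M\times\R$. On the covering $y\in\R$, the pair $(\lambda,J)$ is invariant under translations of $\vartheta$ and rotations of $w$.

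The derivation of \eqref{graph} is valid in any dimension. The graph of a small section $v=(v^0,w)$ over $\tp_0$ is therefore $J$--holomorphic exactly when $Lv=Q(v)$. By rotational symmetry $L=L_0\oplus L_1$, and $L_1$ is complex--linear. Since $f$ is flat along $x=0$, we have
\[L_0=\partial_s+\I\partial_t+o(1)\]
in the unit frame lifted from $\partial_x$. The operator $L_1$ is invariant under translations of $t$. It differs by a bounded term from $D_s+\I D_t$, where $D$ is the connection defined by $\Theta$. Hence, by \eqref{mono},
\[L_1=\partial_s+\I\partial_t-p(s),\qquad|\operatorname{Re}p-p_0|\le B\]
for some constant $B>0$.

Choose $b>4B$ such that $c=3b/2$ is not an integer. Let $C^{l}_b$ be the space of sections on $s\ge1$ with finite norm
\[\sup_s\,e^{bs}\,\|v\|_{C^{l,1/2}([s,s+1]\times\mathbb S_{2\pi})}.\]
Each local norm is computed after a deck transformation which brings $y(s)$ into $[0,2\pi]$. In these frames the coefficients of $L$ and $Q$ have uniformly bounded derivatives.

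\begin{lemma}\label{inverse}
After a shift of $s$, there is a bounded linear map $G$, from the sections in $C^0_{2b}$ which vanish for $s\le2$ to $C^1_c$, such that $LGq=q$.
\end{lemma}

\begin{proof}
Extend $q$ by zero to $s\ge0$. By interior elliptic estimates, it suffices to find a solution, linear in $q$, with $\|v(s)\|\le Ce^{-cs}\|q\|_{C^0_{2b}}$ for $s\ge0$.

Since $c\notin\Z$, the operator $\partial_s+\I\partial_t$ has a bounded right inverse for the norm $\sup e^{cs}|v|$, given by convolution. Shift $s$ so that the remaining term of $L_0$ is small. A Neumann series then gives a right inverse of $L_0$.

For $L_1$, the Fourier coefficients must satisfy $w_k'=(k+p)w_k+q_k$. Let $s_k$ be the first $s\ge0$ at which $k+p_0(s)+B\le-c$, and impose $w_k(s_k)=0$. Because $p_0$ decreases, $k+\operatorname{Re}p\le-c$ for $s\ge s_k$, while $k+\operatorname{Re}p>-c-2B$ for $s<s_k$. Integrating away from $s_k$ in either direction gives
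\[e^{cs}|w_k(s)|\le\int_0^\infty e^{(c+2B)\sigma}|q_k(\sigma)|\,d\sigma.\]
Since $c+2B<2b$, Minkowski's inequality gives the required bound.
\end{proof}

Let $h_k$ solve $h_k'=(k+p)h_k$. Since $\operatorname{Re}p\to-\infty$, the function $e^{bs}|h_k(s)|$ tends to zero as $s\to\infty$. Normalize its maximum on $s\ge0$ to be $1$, and let this maximum be attained at $\sigma_k$. On any fixed bounded interval this function grows at a rate at least $k-C$. Hence $\sigma_k\to\infty$ and $h_k\to0$ locally uniformly as $k\to\infty$.

We can therefore choose $k_1<k_2<\cdots$ inductively so that the levels $\ell_j=\sigma_{k_j}$ increase, $\ell_j\ge j^2$, and
\[e^{b\ell_j}|h_{k_l}(\ell_j)|\le2^{-j-1}\qquad\text{for all }l\ne j.\]
The section
\[v_*=\Big(0,\ \sum_{j\ge1}2^{-j}h_{k_j}(s)e^{\I k_jt}\Big)\]
solves $Lv_*=0$ and is bounded by $e^{-bs}$. By interior estimates it belongs to $C^1_b$.

Let $\chi(s)$ be a cut--off function equal to $0$ for $s\le2$ and to $1$ for $s\ge3$. Since $Q$ vanishes to second order, it maps a ball of radius $O(\varepsilon)$ in $C^1_b$ into $C^0_{2b}$, with Lipschitz constant $O(\varepsilon)$. For small $\varepsilon>0$ the contraction principle gives a solution $v=(v^0,w)\in C^1_b$ of
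\[v=\varepsilon v_*+G(\chi Q(v)).\]
It satisfies $Lv=Q(v)$ for $s\ge3$, and is smooth there by ellipticity. Moreover $v-\varepsilon v_*=O(e^{-cs})$.

On the circle $s=\ell_j$, the $j$--th term of $\varepsilon v_*$ has modulus $\varepsilon2^{-j}e^{-b\ell_j}$. The other terms contribute at most half of this. The remainder $O(e^{-c\ell_j})$ is negligible for large $j$, because $\ell_j\ge j^2$. So $w$ has no zeros on this circle, and has winding number $k_j$. It follows that $w$ vanishes somewhere between $\ell_j$ and $\ell_{j+1}$, for every large $j$.

The graph of $(v^0,w)$ is a $J$--holomorphic half--cylinder, and by symmetry so is the graph of $(v^0,-w)$. Their complex structures converge to that of $\tp_0$, so they are conformally punctured discs. Their energies are finite by Stokes' theorem. Thus both are ends.

The map $\cE$ is injective on a small disc bundle over $\tp_0$. Indeed $a$ determines $s$, and the circles $\psi_0(s,\cdot)$ are uniformly embedded. The two ends therefore meet exactly over the zeros of $w$. They meet at arbitrarily high levels, but are disjoint at the levels $a(\ell_j)$ for large $j$.

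Finally, take the product of $M$ with a small ball in $\C^l$ and add $\frac12\operatorname{Im}\sum\bar w'_idw'_i$ to $\lambda$. Extend $J$ so that it equals $J\oplus\I$ along $w'=0$. The same two ends then give an example in dimension $5+2l$. This proves Theorem 3.

\section{References}

\noindent[1] Bourgeois, F. {\em A Morse--Bott approach to contact homology}, PhD thesis, Stanford 2002

\noindent[2] Brieskorn, E. and Kn\"orrer, H. {\em Plane Algebraic Curves}, Birkh\"auser 1986

\noindent[3] Cristofaro-Gardiner, D., Hryniewicz, U., Hutchings, M. and Liu, H. {\em Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture}, arXiv:2310.07636

\noindent[4] Floer, A., Hofer, H. and Salamon, D. {\em Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995) 251--292

\noindent[5] Harris, A. and Paternain, G. {\em Dynamically convex Finsler metrics and $J$--holomorphic embedding of asymptotic cylinders}, arXiv:math/0701616

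\noindent[6] Harris, A. and Wysocki, K. {\em Branch structure of $J$--holomorphic curves near periodic orbits of a contact manifold}, Trans. Amer. Math. Soc. 360 (2008) 2131--2152

\noindent[7] Hofer, H. {\em Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. 114 (1993) 515--563

\noindent[8] Hofer, H., Wysocki, K. and Zehnder, E. {\em Properties of pseudoholomorphic curves in symplectisations I: Asymptotics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996) 337--379

\noindent[9] Hofer, H., Wysocki, K. and Zehnder, E. {\em Properties of pseudoholomorphic curves in symplectisations II: Embedding controls and algebraic invariants}, Geom. Funct. Anal. 5 (1995) 270--328

\noindent[10] Hofer, H., Wysocki, K. and Zehnder, E. {\em Properties of pseudoholomorphic curves in symplectisations IV: Asymptotics with degeneracies}, in ``Contact and Symplectic Geometry'', Cambridge (1996) 78--117

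\noindent[11] Hutchings, M. {\em An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. 4 (2002) 313--361

\noindent[12] McDuff, D. {\em Singularities of $J$--holomorphic curves in almost complex 4--manifolds}, J. Geom. Anal. 2 (1992) 249--266

\noindent[13] Micallef, M. and White, B. {\em The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995) 35--85

\noindent[14] Siefring, R. {\em Relative asymptotic behavior of pseudoholomorphic half--cylinders}, Comm. Pure Appl. Math. 61 (2008) 1631--1684

\noindent[15] Siefring, R. {\em Intersection theory of punctured pseudoholomorphic curves}, Geom. Topol. 15 (2011) 2351--2457

\noindent[16] Siefring, R. {\em Finite--energy pseudoholomorphic planes with multiple asymptotic limits}, Math. Ann. 368 (2017) 367--390; arXiv:1607.00324

\noindent[17] Sikorav, J.--C. {\em Singularities of $J$--holomorphic curves}, Math. Z. 226 (1997) 359--373

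\noindent[18] Wendl, C. {\em Lectures on Symplectic Field Theory}, arXiv:1612.01009

\end{document}
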